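\documentclass{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{mathtools,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\D}{\Delta}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[The elastic line at depinning]{The elastic line at depinning: roughness,
critical force, and the failure of dimensional reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Perturbation theory predicts that the quenched Edwards--Wilkinson line has roughness
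exponent $3/2$ at its depinning threshold. This prediction, known as dimensional
reduction, has long been believed to be wrong. We prove that the exponent is strictly
less than $3/2$ for a class of media that includes Gaussian and Poissonian ones. We also
show that the critical force of a sample of length $N$ lies within $N^{-1/2-\delta}$ of
its limit, and that the heights of the Oslo ricepile fluctuate by at most $N^{1/2-\delta}$.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{quenched Edwards--Wilkinson line} is the standard model of an elastic interface
pushed through a random medium \cite{Wie22}. Each $x\in\Z$ carries a height $u_x$, which
evolves by
\begin{equation}\label{eq:qew}
  \dot u_x=\nabla^2u_x+F-f_x(u_x),\qquad \nabla^2u_x=u_{x+1}-2u_x+u_{x-1}.
\end{equation}
Here $F$ is the driving force, and the \emph{columns} $f_x$ are i.i.d.\ random functions.
A configuration is \emph{blocked} at force $F$ if $\nabla^2u_x+F\le f_x(u_x)$ for all $x$.
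A line that starts below a blocked configuration never passes it \cite{Mid92}, so the
depinning threshold is the force at which blocked configurations disappear.

We let heights take values in $\HH=\R$, or in $\HH=\Z$ when we treat the Oslo model.
Throughout, the columns $f_x\colon\HH\to\HH$ satisfy the following.
\begin{enumerate}[label=(A\arabic*)]
\item The function $f_x$ is continuous, and its law is invariant under translations of $\HH$.
\item There are independent variables $(\omega_{x,j})_{x,j\in\Z}$ and a constant $r$ such
  that $f_x(u)$ is a function of the $\omega_{x,j}$ with $|j-u|\le r$.
\item The variable $\sup_{0\le u\le1}|f_x(u)|$ has a finite exponential moment.
\end{enumerate}
For example, $f_x$ may be the convolution of a smooth compactly supported function with
white noise or with a Poisson process. We write $F_c$ for the infinite-volume critical
force, a constant defined in \eqref{eq:Fc}.

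If one replaces $f_x(u_x)$ by $f_x(0)$, the model becomes linear, and a piece of line of
length $N$ has height fluctuations of order $N^{3/2}$ \cite{Lar70}. Expanding the true
model in the strength of the disorder gives the same answer to all orders \cite{EL77}.
This is called \emph{dimensional reduction}. It is expected to fail because the line has
many metastable states, and the renormalization theory of depinning
\cite{NSTL92,NF93} is built on its failure. Simulations give the exponent $1.25$ in place
of $3/2$ \cite{FBK13,GDM16}.

Rigorous work on models of this kind has established pinned and ballistic phases and
finite-size criteria for them \cite{DDS11,DS12,BT15}. Roughness bounds are known for
\emph{ground states} of disordered interfaces \cite{DEHP24}, but the line at depinning is
not an energy minimizer. We know of no earlier proof that its exponent is less than $3/2$.

We give such a proof here. It starts from an idea of Johnson, Junge, and Meisel
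\cite{JJM26} for activated random walk: a subinterval feels the rest of the system only
through two boundary values, so an estimate for fixed boundary values extends to the true
random ones by a union bound. We obtain three results.
\begin{description}
\item[Roughness] The driven line is smoother than dimensional reduction predicts, by a
  power of the length scale.
\item[Critical force] The threshold of a finite sample converges faster than an average of
  independent forces, again by a power.
\item[The Oslo model] The height profile of this ricepile has subdiffusive fluctuations.
\end{description}
In all statements, $C,c,\delta>0$ depend only on the law of the medium.

\subsection{Roughness}
The usual way to hold the line at its threshold is to replace $F$ by a weak spring force
$\mu^2(a-u_x)$ and to increase $a$ slowly from $-\infty$. The line then rests in its
lowest blocked configuration. Accordingly, let $u^{\mu}$ be the pointwise infimum of all
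$u\in\R^\Z$ with $u_x\ge-o(|x|)$ and
\begin{equation}\label{eq:massive}
  \nabla^2u_x+\mu^2(a-u_x)\le f_x(u_x)\qquad\text{for all }x.
\end{equation}
The spring sets the length scale $1/\mu$, and dimensional reduction predicts
$\Var u^\mu_0\sim\frac14\mu^{-3}\Var f_0(0)$ as $\mu\to0$.

\begin{thm}\label{thm:rough}
Let $\HH=\R$. For all $a\in\R$ and $0<\mu\le1/8$,
\[
  \E\bigl(u^\mu_0-a+F_c/\mu^2\bigr)^2\le C\mu^{-3+2\delta}.
\]
\end{thm}

\subsection{Critical force}
A second standard setting is a ring $\Z/N\Z$ with a window of heights
\cite{RK02,BR04}. Let $F_c(N,M)$ be the supremum of the forces at which some
configuration on the ring with $u_0\in[0,M]$ is blocked. Call such a configuration
\emph{critical} if it is blocked at $F_c(N,M)$. Write $\osc u=\max u-\min u$.

\begin{thm}\label{thm:force}
Let $\HH=\R$ and $M\ge0$. With probability at least $1-C(1+M)e^{-N^\delta}$, we have
\[
  |F_c(N,M)-F_c|\le N^{-1/2-\delta},
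\]
critical configurations exist, and each of them satisfies $\osc u\le N^{3/2-\delta}$.
\end{thm}

In the linear model the threshold is the mean of $f_1(0),\dots,f_N(0)$, which fluctuates
on the order of $N^{-1/2}$.

\subsection{The Oslo model}
The Oslo ricepile \cite{CCFFJ96} has $h_x$ grains at each site $1\le x\le N$, with
$h_{N+1}=0$. When $h_x-h_{x+1}$ exceeds a threshold, site $x$ topples and passes a grain
to $x+1$. Grains passed on from site $N$ are lost. Thresholds are uniform on $\{1,2\}$ and
are drawn afresh after each toppling. Starting from the empty pile, we add grains at site
$1$ and stabilize after each addition. The toppling counts form an elastic line with
integer heights \cite{PB96,Pru03}, in the medium where the $f_x(u)$ are i.i.d.\ and uniform
on $\{1,2\}$.

\begin{thm}\label{thm:oslo}
Suppose that $t\ge10N^2$ grains have been added. With probability at least
$1-Ce^{-N^\delta}$,
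\[
  \max_{1\le x\le N}\bigl|h_x-F_c\,(N+1-x)\bigr|\le N^{1/2-\delta},
\]
and the next avalanche has at most $N^{5/2-\delta}$ topplings.
\end{thm}

In particular, the sum $h_1$ of the $N$ slopes has variance $O(N^{1-2\delta})$ at
stationarity. Grassberger, Dhar, and Mohanty observed this hyperuniformity numerically
\cite{GDM16}.

\subsection{Critical exponents}
The roughness exponent $\zeta$, the finite-size exponent $\nu$, and the avalanche dimension
$D$ are conjectured to equal $5/4$, $4/3$, and $9/4$ \cite{GDM16}. Our theorems give
$\zeta<3/2$, $\nu<2$, and $D<5/2$. We do not prove that these exponents exist as limits,
and our $\delta$ is not explicit. The proof is specific to one dimension.

\subsection{Proof sketches}
We read a blocked configuration from left to right as a directed path whose state is a
height and a slope. The layer percolation of Hoffman, Johnson, and Junge \cite{HJJ24}
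treats odometers of activated random walk in the same way. Let $X_n$ be the largest
increase in slope that a path can achieve in $n$ steps at force $F_c$, and let $\D_n$ be
the scale of its fluctuations. All three theorems follow from the bound $\D_n\le Cn^\chi$
with $\chi<1/2$.

We apply the union bound of \cite{JJM26} at every scale $\ell$, after rounding the
boundary height to precision $\ell\D_\ell$ and the boundary slope to precision $\D_\ell$.
Rounding makes the cost depend on a ratio of scales and not on the size of the system.

Next we cut $[0,n]$ into $K$ blocks and expose them in order, as in Kesten's martingale
method \cite{Kes93}. The contribution of a block to the variance is controlled by how well
the past predicts where an optimal path crosses the end of the block. This kind of link
between variance and delocalization is familiar from \cite{BKS03,Cha14}. We show that the
prediction is poor. At most scales, the past offers a cheap detour below any given
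crossing point. At many of these scales, the future has a fixed chance of making the
detour profitable. This gives $\D_n\le\frac12\sqrt K\,\D_{n/K}$ for a fixed $K$, unless
$\D_n$ is already growing slowly, and we iterate.

Basu, Sidoravicius, and Sly \cite{BSS26} and Armstrong and Bou-Rabee \cite{AB26} used
induction on scales to gain a power in rotationally invariant first-passage percolation,
and our argument has the same overall shape. In our problem, a gain in slope redirects the
rest of the path, so $X_n$ is not a maximum of sums along fixed paths and is not Lipschitz
in the medium. Lemma~\ref{lem:Y} is what lets us work without this property.

\section{Setup and notation}\label{sec:setup}

A \emph{state} is a pair $(u,v)\in\HH^2$, consisting of a height and a slope. We refer to
$x$ as time. An \emph{$F$-path} on $[y,y']$ is a sequence of states such that
\begin{equation}\label{eq:path}
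  u_{x+1}=u_x+v_{x+1},\qquad v_{x+1}\le v_x+f_x(u_x)-F\qquad(y\le x<y').
\end{equation}
It uses the columns $y,\dots,y'-1$, and its \emph{gain} is $v_{y'}-v_y$. Raising the
initial slope preserves \eqref{eq:path}. Thus a path ending at $(u,v)$ can be continued by
any path starting from $(u,v')$ with $v'\le v$.

By (A3), almost surely $f_x(u)=O(\log|u|)$ as $|u|\to\infty$. So the paths of a given
length that start in a compact set and end with at least a given slope form a compact set.
The optima below are therefore attained, and we break ties lexicographically.

For any deterministic sequence $(\varphi_x)$ in $\HH$, the columns
$f_x(\,\cdot+\varphi_x)$ have the same joint law as the original ones. We call this
\emph{tilting}. By tilting with an affine $\varphi$, the law of the set of paths from a
given state depends on that state only through an affine shift. When $\HH=\R$, tilting
with a quadratic $\varphi$ turns $F$-paths into $(F+\epsilon)$-paths and subtracts
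$\epsilon y$ from the slope after $y$ steps.

\begin{lemma}\label{lem:cross}
Let $P$ and $Q$ be $F$-paths on $[y,y']$. Suppose that $P$ is strictly below $Q$ at time
$y$ and weakly above it at time $y'$. Then $Q$ can be \emph{joined} from the initial state
of $P$: some $F$-path from this state ends at the final height of $Q$, with at least the
final slope of $Q$.
\end{lemma}
\begin{proof}
Let $x$ be the first time that $u^P_x\ge u^Q_x$. Follow $P$ until time $x-1$, step to
$u_x^Q$, and then follow $Q$. The slope of the connecting step lies between $v^Q_x$ and
$v^P_x$.
\end{proof}

Let $X_n^w$ be the largest gain of an $F$-path of $n$ steps from $[0,w]\times\{0\}$, and
let $X_n=X_n^0$. The next lemma is a coarse-graining bound in the spirit of
\cite{Ale97}.

\begin{lemma}\label{lem:iterate}
For $w,b,\theta>0$, let $\cN=\sum e^{\theta kb}$, where the sum is over all $(j,k)\in\Z^2$
such that some $F$-path of $n$ steps from $[0,w]\times\{0\}$ ends in
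$[jw,(j+1)w]\times((k-1)b,kb]$. Then $\E e^{\theta X^w_{in}}\le(\E\cN)^i$ for all $i\ge0$.
\end{lemma}
\begin{proof}
Condition on the first $n$ columns. For each cell $(j,k)$ that is reached, the largest
final slope of a continuation from that cell is at most $kb$ plus a copy of
$X^w_{(i-1)n}$. Sum over the cells and use induction.
\end{proof}

Take $F=0$ for the moment. Continuing an optimal path optimally shows that $X_{n+m}$
dominates the sum of independent copies of $X_n$ and $X_m$. Lemma~\ref{lem:iterate} with
$n=w=b=1$ and small $\theta$ gives $\E X_n\le Cn$. Hence we may define
\begin{equation}\label{eq:Fc}
  F_c=\lim_{n\to\infty}\frac{\E X_n}{n}=\sup_n\frac{\E X_n}{n}\qquad(\text{with }F=0).
\end{equation}
From now on, \emph{path} means $F_c$-path, and $X_n^w$ is defined with $F=F_c$. By tilting,
\begin{equation}\label{eq:mean}
  \E X_n\le0\qquad\text{and}\qquad \E X_n/n\to0.
\end{equation}

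When $\HH=\Z$, we replace $F_c$ in \eqref{eq:path} by
$\lfloor(x+1)F_c\rfloor-\lfloor xF_c\rfloor$, so that the tilt is integral, and we round
any prescribed height or slope to an integer. This shifts slopes by $O(1)$, and heights by
$O(\ell)$ over $\ell$ steps. Each estimate below either holds up to a constant factor or
has a margin in slope that tends to infinity, so we do not display these corrections.

Our main estimate is the following.

\begin{thm}\label{thm:main}
There is $0<\chi<1/2$ such that for all $n\ge1$ and $s\ge0$, each of the following holds
with probability at least $1-Ce^{-cs}$.
\begin{enumerate}[(a)]
\item No path from $[0,1]\times\{0\}$ exceeds slope $sn^\chi$ within $n$ steps.
\item Some path of $n$ steps from $(0,0)$ has all its slopes in $[-sn^\chi,sn^\chi]$.
\end{enumerate}
\end{thm}

\section{The fluctuation scale}\label{sec:scale}

A \emph{scale} is a power of $2$. Let $Z_n(\D)=\max(X_n^{n\D},-X_n)$, which is
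nonnegative. By (A3) we can fix $\D_1\ge1$ such that
\begin{equation}\label{eq:scale}
  \E\exp\bigl(Z_n(\D_n)/\D_n\bigr)\le2
\end{equation}
holds for $n=1$. For each scale $n\ge2$, let $\D_n=2^{2/5+i}\D_{n/2}$, where $i\ge0$ is the
least integer for which \eqref{eq:scale} holds. Lemma~\ref{lem:basic}(i) shows inductively
that $i$ exists. We call $n$ \emph{sharp} if $i\ge1$. By construction,
\begin{equation}\label{eq:lower}
  \D_\ell\le(\ell/n)^{2/5}\D_n\qquad\text{for scales }\ell\le n.
\end{equation}

\subsection{A union bound over boundary states}

\begin{lemma}\label{lem:tube}
Let $n$ be a scale, $I$ a time interval of length at most $n$, and $\bar u$ an affine
function with slope $\bar v$. There is a variable $\xi\ge0$, determined by the columns
used on $I$, with $\E e^\xi\le2$ and the following property. For every $U\ge\D_n$, each
path on a subinterval of $I$ that satisfies $|u-\bar u|\le nU$ and $|v-\bar v|\le U$
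throughout has gain at most $C\D_n\bigl(\xi+\log(2U/\D_n)\bigr)$.
\end{lemma}
\begin{proof}
Consider the dyadic blocks $J=[y,y+\ell]\subseteq I$, where $\ell=2^{-i}n$ and $\ell$
divides $y-\min I$. For $j,k\in\Z$, let $G_{J,j,k}$ be the largest gain on $J$ of a path
that starts with height in $\bar u(y)+[j,j+1]\ell\D_\ell$ and slope $\bar v+k\D_\ell$. By
tilting, $\E e^{G_{J,j,k}/\D_\ell}\le2$. So for a small constant $c$, the variable
\[
  \xi=\log\biggl(1+c\sum_{J,j,k}\frac{e^{G_{J,j,k}/\D_\ell}}{4^i(1+j^2)(1+k^2)}\biggr)
\]
satisfies $\E e^\xi\le2$. Take a path as in the statement whose time interval contains
$J$, and round up its slope at the start of $J$. It is then counted by some $G_{J,j,k}$
with $|j|,|k|\le1+2^iU/\D_\ell$. Its gain on $J$ is therefore at most
$C\D_\ell(\xi+1+i+\log(U/\D_\ell))$. Every subinterval of $I$ splits into dyadic blocks,
with at most two of each length. Sum over these blocks, using \eqref{eq:lower} and
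$\D_\ell\log(\D_n/\D_\ell)\le C\sqrt{\D_\ell\D_n}$.
\end{proof}

\begin{cor}\label{cor:linear}
Let $I$ have length at most $kn$, and let $0<\eta<1$. There is a variable $\Gamma\ge0$,
determined by the columns used on $I$, with
\[
  \P\bigl(\Gamma>C\D_n(k\log(2k/\eta)+s)\bigr)\le e^{-s}\qquad(s\ge0),
\]
such that for every $U\ge0$, each path on a subinterval of $I$ with
$|u-\bar u|\le4k^2nU$ and $|v-\bar v|\le U$ has gain at most $\eta U+\Gamma$.
\end{cor}
\begin{proof}
We may assume that $U\ge\D_n$. Apply Lemma~\ref{lem:tube} to $k$ consecutive intervals.
This bounds the gain by $C\D_n(\xi_1+\dots+\xi_k+k\log(8k^2U/\D_n))$, with the $\xi_i$
independent. Now use $\log(zz')\le z+\log z'$ with $z=\eta U/(Ck\D_n)$.
\end{proof}

Take $\eta=1/10$ and $\bar u=0$. Consider a path of at most $kn$ steps that starts with
slope $0$ at a height of modulus at most $knU_0$, and ends with slope at least $-U_0$. Put
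$U=\max(U_0,\max|v|)$. The heights of the path are bounded by $2knU$, so all its slopes lie
between $-U_0-U/10-\Gamma$ and $U/10+\Gamma$. Solving for $U$ gives the
\emph{confinement bound}
\begin{equation}\label{eq:confine}
  -2(U_0+\Gamma)\le v\le U_0/9+2\Gamma\qquad\text{along the whole path.}
\end{equation}

An \emph{$H$-band from} $(u,v)$ is a path that starts at this state and has all its slopes
within $H$ of $v$. An \emph{$H$-band into} $(u,v)$ is such a path that ends at this state.

\begin{lemma}\label{lem:basic}
\leavevmode
\begin{enumerate}[(i)]
\item We have $\D_{2n}\le C\D_n$.
\item For every $\lambda>0$, we have $\limsup_n\E\exp(\lambda Z_n(\D_n)/\D_n)<\infty$.
\item With probability at least $1-Ce^{-cs}$, there are $s\D_n$-bands of $n$ steps from and
  into a given state, and no path from $[0,n\D_n]\times\{0\}$ exceeds slope $s\D_n$ within
  $n$ steps.
\end{enumerate}
\end{lemma}
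\begin{proof}
By \eqref{eq:confine} and superadditivity,
\[
  Z_{kn}(\D)\le\D/9+2\Gamma+Z^{(1)}+\dots+Z^{(k)},
\]
where the $Z^{(i)}$ are independent copies of the negative part $X_n^-$. Call the random
part of the right side $S$. Then $\E e^{cS/\D_n}\le C_k$, with $c$ independent of $k$.
Taking $k=2$ and $\D\ge C\D_n$ proves (i). Taking $k$ to be a scale with
$ck^{2/5}\ge\lambda$ and using \eqref{eq:lower} proves (ii).

For the first band in (iii), apply \eqref{eq:confine} with $U_0=X_n^-$ to an optimal path.
For a band into $(u,v)$ at time $y$, take a band from $(u-v,-v)$ for the columns
$f_{y-1},f_{y-2},\dots$ and read it backward. For the last claim, stop the path when its
slope is largest and apply \eqref{eq:confine} with $U_0=\D_n$.
\end{proof}

\subsection{Comparable scales}\label{sec:window}
We will often fix a large scale $K$ and take $n\ge n_0(K)$. We say that an event holds
\emph{with overwhelming probability} (w.o.p.)\ if it fails with probability at most
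$Ce^{-c\log^2K}$. This property is preserved by intersections of $K^{O(1)}$ events.

The \emph{window} consists of the times in $[0,Kn]$ and the states with
$|u|\le K^{10}n\D_n$ and $|v|\le K^{10}\D_n$. For scales $\ell\in[n/K,n]$, put
$H_\ell=\D_\ell\log^2K$. Since $\D_n/\D_\ell\le K^C$, Lemmas~\ref{lem:tube}
and~\ref{lem:basic} show that the following hold w.o.p.
\begin{enumerate}[label=(W\arabic*)]
\item Every path in the window gains at most $H_\ell$ in any $4\ell$ or fewer consecutive
  steps.
\item There is an $H_\ell$-band of $4\ell$ steps from each of $K^{O(1)}$ given states.
  These states may be random if they are independent of the columns that their bands use.
\end{enumerate}
Together with Lemma~\ref{lem:cross}, property (W1) has the following consequence.
\begin{enumerate}[label=(W\arabic*),start=3]
\item Suppose that there is an $H_\ell$-band of $\ell$ steps from $(u,v)$. Let $Q$ be a
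  path of at least $\ell$ steps in the window that starts at the same time, with height in
  $[u,u+j\ell H_\ell]$ and slope at most $v-(j+2)H_\ell$. Then $Q$ can be joined from
  $(u,v)$.
\end{enumerate}

\subsection{Sharp scales}
At a sharp scale, a path has a positive chance of beating the critical force by an amount
of order $\D_n$. Otherwise, good paths would be nearly straight, and there are too few
straight lines to sustain the rate $F_c$.

\begin{prop}\label{prop:sharp}
There is $c_1>0$ such that for each large enough sharp scale $n$, some $t\le n$ satisfies
$\P(X_t\ge c_1\D_n)\ge c_1$. In particular, $\Var X_t\ge c_1^3\D_n^2$.
\end{prop}
\begin{proof}
The second claim follows from the first and \eqref{eq:mean}. If the first claim fails,
then along a sequence of sharp scales $n\to\infty$,
\begin{equation}\label{eq:notail}
  \max_{t\le n}\P(X_t>\epsilon\D_n)\to0\qquad\text{for every }\epsilon>0.
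\end{equation}

\emph{Step 1: small cells behave like points.} Let $\ell=n/K$, $H=H_\ell$, and
$\ell\le t\le n$. By \eqref{eq:confine}, the optimal path for $X_t^{\ell H}$ lies in the
window w.o.p. By (W3), it can then be joined from $(0,3H)$. Hence for all $z$,
\begin{equation}\label{eq:cell}
  \P(X_t^{\ell H}>z+3H)\le\P(X_t>z)+Ce^{-c\log^2K}.
\end{equation}

\emph{Step 2: no path gains much.} We claim that for each fixed $Q$, the largest gain of
any path in the region $0\le x\le Qn$, $|u|\le Qn\D_n$, $|v|\le Q\D_n$ is $o(\D_n)$ in
probability. It suffices to treat paths of at most $n$ steps. Trim the time interval so
that its endpoints are multiples of $\ell$, and round the initial slope up to $H\Z$. By
(W1) this costs at most $3H$. Place the initial height in a grid interval of length
$\ell H$. There are $K^{O(1)}$ outcomes of this rounding, and we apply \eqref{eq:cell} with
$z=H$ to each. By \eqref{eq:notail}, the probability of a gain above $7H$ has limit
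superior at most $K^{O(1)}e^{-c\log^2K}$. Since $H\le\D_nK^{-2/5}\log^2K$, letting
$K\to\infty$ proves the claim.

By this claim and \eqref{eq:confine}, the positive part of $X_n^{n\D_n}/\D_n$ tends to $0$
in probability. Sharpness gives $\E\exp(2Z_n(\D_n)/\D_n)>2$. In view of
Lemma~\ref{lem:basic}(ii), there must be $\kappa>0$ such that
$\P(X_n\le-2\kappa\D_n)\ge2\kappa$ along a subsequence. By \eqref{eq:cell} with a large
fixed $K$, there is then $\eta>0$ with
\begin{equation}\label{eq:loss}
  \P\bigl(X_n^{\eta n\D_n}\le-\kappa\D_n\bigr)\ge\kappa.
\end{equation}

\emph{Step 3: long paths lose.} Fix a large scale $k$. Put $b=k^{-2}\D_n$, $w=nb$,
$\theta=1/b$, and $S=X_{kn}^w$. By Step~2 and \eqref{eq:confine}, $S^+/\D_n\to0$ in
probability. Moreover, outside an event of vanishing probability, if
$S\ge-k^{-3/2}\D_n$ then the optimal path satisfies
\[
  |v|\le2k^{-3/2}\D_n\qquad\text{and}\qquad|u|\le3k^{-1/2}n\D_n\le\eta n\D_n/2
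\]
throughout. In that case, in each of the $k$ consecutive blocks of length $n$, the best
gain from the heights $|u|\le\eta n\D_n/2$ and the slope $2k^{-3/2}\D_n$ exceeds
$-\kappa\D_n$. These $k$ events are independent. So \eqref{eq:loss} and the uniform
integrability from Lemma~\ref{lem:basic}(ii) give
\[
  \limsup_n\E e^{2\theta S}\le(1-\kappa)^k+e^{-2\sqrt k}.
\]

Now form the sum $\cN$ of Lemma~\ref{lem:iterate} for paths of $kn$ steps. By
\eqref{eq:confine}, at most $Ck(|v|+b+\Gamma)/b$ cells are reached at each slope level
$v\in b\Z$, and none are reached if $v>S+b$. Hence
$\cN\le Ck\bigl(1+(|S|+\Gamma)/b\bigr)e^{\theta S}$. Both $S$ and $\Gamma$ have $L^2$ norm
at most $Ck^2\D_n$, so $\E\cN\le Ck^5(\E e^{2\theta S})^{1/2}$. This is less than $1/2$ if
$k$ and then $n$ are large. Lemma~\ref{lem:iterate} and Jensen's inequality now give
$\E X_{ikn}\le-ib\log2$ for all $i$, contradicting \eqref{eq:mean}.
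\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We keep the conventions of Section~\ref{sec:window}, with $K$ a power of $8$. Put
\[
  m=n/K,\qquad V=H_n,\qquad w=3mV.
\]
The \emph{core} is the set of states with $|u|\le nV$ and $|v|\le V$. Fix $m<t\le n$, and
cut $[0,t]$ into at most $K$ blocks with lengths in $[m,2m]$. Let $\F_x$ be the
$\sigma$-field generated by the $\omega_{y,j}$ with $y<x$.

\subsection{Variance and localization}
Let $x$ be the right endpoint of a block. Let $A(u)$ be the largest slope with which a path
from $(0,0)$ at time $0$ can arrive at height $u$ at time $x$, with $A(u)=-\infty$ if
there is no such path. Let $-B(u)$ be the least $v$ such that some path from $(u,v)$ at
time $x$ has $v_t\ge0$. Put
\[
  Y=\max_u\bigl(A(u)+B(u)\bigr).
\]

\begin{lemma}\label{lem:Y}
Given $\F_x$, the variables $Y$ and $X_t$ have the same law.
\end{lemma}
\begin{proof}
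For $z\in\HH$, define $B_z$ like $B$ but with the requirement $v_t\ge z$. Then $X_t\ge z$ if
and only if $A(u)+B_z(u)\ge0$ for some $u$. Tilt the columns $y\ge x$ by $z(y-x)$. This
shows that the process $B_z$ has the law of $B-z$. Both are independent of $\F_x$.
\end{proof}

Let $u^*$ be the maximizer in $Y$. Let $\gamma$ consist of the two paths that realize
$A(u^*)$ and $B(u^*)$, and let $U$ be the largest modulus of their slopes. The slope of
$\gamma$ starts at $0$, jumps by $-Y$ at time $x$, and ends at a nonnegative value. By
Corollary~\ref{cor:linear}, $U\le2(U/10+\Gamma)+|Y|$. By Lemmas~\ref{lem:Y}
and~\ref{lem:basic}(iii), $Y/\D_n$ has exponential tails. Thus $\gamma$ lies in the core
w.o.p.

Cover $[-nV-r,nV+r]$ by $O(K)$ disjoint intervals of length $w$, which we call
\emph{strips}. Let $J_i$ be the $i$th strip enlarged by $w$ on each side, and put
\[
  q_x=\E\max_i\P(u^*\in J_i\mid\F_x).
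\]

\begin{prop}\label{prop:var}
With the sum running over the right endpoints of the blocks,
\[
  \Var X_t\le C\D_m^2\log^4K\,\Bigl(1+\sum_xq_x\Bigr).
\]
\end{prop}
\begin{proof}
Consider a block $[x',x]$ and write $H=H_m$. Group the variables $\omega_{y,j}$ with
$x'\le y<x$ according to the strip that contains $j$. Those in no strip form one more
group, for which we set $J_i=\emptyset$. Let $Y^i$ be the value of $Y$ after group $i$ is
resampled. We claim that w.o.p.
\begin{equation}\label{eq:repair}
  Y-Y^i\le17H\,\mathbf 1\{u^*\in J_i\}.
\end{equation}
Within the block, $\gamma$ stays within $2mV$ of $u^*$. If $u^*\notin J_i$, then $\gamma$
is unaffected by the resampling, and $Y^i\ge Y$.

Otherwise we repair $\gamma$. Divide the core heights into intervals of length $mH$. In
each interval, choose a state of largest slope among those that paths from the origin
reach at time $x'$ without leaving the core. Take $H$-bands across the resampled block from
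each chosen height, with every initial slope in $H\Z$ that lies in the window. From their
final heights, take further $H$-bands with each of these initial slopes. All these bands
exist w.o.p.\ by (W2).

Let $\bar v$ be the mean slope of the steps of $\gamma$ in the block, and let $v_{x'}$ be
its slope at time $x'$. By (W1), $A(u^*)-H\le\bar v\le v_{x'}+H$. Start from the chosen
state in the same interval as $\gamma$, and follow a band with initial slope in
$[\bar v-3H,\bar v-2H]$. It ends at a height $u'\in[u^*-9mH,u^*]$, with slope at least
$A(u^*)-5H$. If $x<t$, then (W3) with $j=9$ gives $B(u')\ge B(u^*)-12H$. If $x=t$, then
$B\equiv0$. This proves \eqref{eq:repair}.

By Lemma~\ref{lem:Y}, $\E[X_t\mid\F_x]=\E[Y\mid\F_x]$. Apply the Efron--Stein inequality to
this variable, conditionally on $\F_{x'}$. With \eqref{eq:repair}, this gives
\[
  \E\bigl(\E[X_t\mid\F_x]-\E[X_t\mid\F_{x'}]\bigr)^2
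  \le CH^2\,\E\sum_i\P(u^*\in J_i\mid\F_x)^2+CK\D_n^2e^{-c\log^2K}.
\]
Each point lies in at most four of the $J_i$, so the first term is at most $CH^2q_x$. The
second is at most $C\D_m^2/K$. Now sum over the blocks.
\end{proof}

For $t\le m$, Lemma~\ref{lem:basic}(iii) gives $\Var X_t\le C\D_m^2$ directly.

We use the following \emph{descent argument} twice. Let $\alpha\ge2/5$ and $K$ be fixed.
Suppose that every large sharp $n$ satisfies $\D_n\le j^\alpha\D_{n/j}$ for some scale
$2\le j\le K$. Scales that are not sharp satisfy this with $j=2$. Step down from $n$ by
these factors, and use Lemma~\ref{lem:basic}(i) for the bounded number of halvings that
remain. This gives $\D_n\le C(n/\ell)^\alpha\D_\ell$ for all scales $\ell\le n$.

Since $q_x\le1$, Propositions~\ref{prop:sharp} and~\ref{prop:var} show that
$\D_n\le C\sqrt K\log^2K\,\D_{n/K}$ for large sharp $n$. Fixing a large $K$ and descending,
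we get
\begin{equation}\label{eq:upper}
  \D_n\le C(n/\ell)^{0.55}\D_\ell\qquad\text{for all scales }\ell\le n.
\end{equation}
To get below $1/2$, we let $K$ vary again and show that $q_x$ is small.

\subsection{Detours in the past}
Call a state $(u,v)$ \emph{accessible} if a path from the origin reaches it at time $x$
without leaving the core. A scale $L\in[m,x]$ is \emph{$\Lambda$-gentle} for $(u,v)$ if for
every $\sigma=2^i\D_L$ with $2^i\ge\Lambda$, there is a height
\begin{equation}\label{eq:gentle}
  u(\sigma)\in[u-6L\sigma,\,u-2L\sigma]\qquad\text{with}\qquad A(u(\sigma))\ge v-8\sigma.
\end{equation}

\begin{lemma}\label{lem:gentle}
For each $\epsilon>0$ there is $\Lambda\ge1$, independent of $K$, such that with
probability at least $1-1/K$, every accessible state has at most $\epsilon\log K$ scales in
$[m,x]$ that are not $\Lambda$-gentle.
\end{lemma}
\begin{proof}
Cover the core by a grid with mesh $m\D_m$ in height and $\D_m$ in slope. It has at most
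$K^C$ points. Fix a grid point $(\bar u,\bar v)$, and let $\bar u(y)=\bar u-(x-y)\bar v$.
Put $I_m=[x-m,x]$, and $I_\ell=[x-\ell,x-\ell/2]$ for scales $m<\ell\le x$. Let $\xi_\ell$
be the variable of Lemma~\ref{lem:tube} for $I_\ell$ at scale $\ell$.

For each scale $L\in[m,x]$ and each $\sigma=2^i\D_L$ with $i\ge0$, we build a path
$P_{L,i}$. It starts at time $x-L$ from the state
$(\bar u(x-L)+2L\sigma,\ \bar v-6\sigma)$. It crosses $I_L,I_{L/2},\dots,I_m$ in turn, each
time along a narrowest band from its current state. Let $b_{\ell,L,i}$ be the width of the
band on $I_\ell$, and put
\[
  \hat\xi_\ell=\log\Bigl(e^{\xi_\ell}
    +\sum_{L\ge\ell}\sum_{i\ge0}\frac{\ell}{2^iL}\,e^{cb_{\ell,L,i}/\D_\ell}\Bigr).
\]
By Lemma~\ref{lem:basic}(iii), $e^{\hat\xi_\ell}$ has bounded conditional mean given the
columns before $I_\ell$. Hence $\E\exp\sum_\ell\hat\xi_\ell\le K^C$. So with probability at
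least $1-1/K$, we have $\sum_\ell\hat\xi_\ell\le C\log K$ at every grid point. On this
event,
\[
  \Xi_L:=\sum_{\ell\le L}(\ell/L)^{2/5}\hat\xi_\ell\le C/\epsilon
\]
for all but $\epsilon\log K$ scales $L$. We show that each such $L$ is gentle for every
accessible state $(u,v)$ whose nearest grid point is $(\bar u,\bar v)$.

Take a path $P$ from the origin to $(u,v)$. Let $y$ be a time at which its slope is least
on $[x-L,x]$, and let $U$ be the largest deviation of its slope from $v$ on $[y,x]$. Then
$P$ gains at least $U$ on some subinterval of $[y,x]$. On $I_\ell\cap[y,x]$, it satisfies
the hypothesis of Lemma~\ref{lem:tube} with $U+2\D_\ell$ in place of $U$. Therefore
\[
  U\le C\sum_{\ell\le L}\D_\ell\bigl(\xi_\ell+\log(4+2U/\D_\ell)\bigr)
   \le C\D_L\bigl(\Xi_L+\log(4+U/\D_L)\bigr),
\]
and so $U\le C_\epsilon\D_L$. Also, the slopes of $P_{L,i}$ stay within
$C\D_L(\Xi_L+i+1)$ of $\bar v-6\sigma$.

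Now let $2^i\ge\Lambda$ with $\Lambda$ large. The slopes of $P$ on $[x-L,x]$ are at least
$\bar v-\sigma$, so $P$ is strictly below $P_{L,i}$ at time $x-L$. The slopes of $P_{L,i}$
lie in $[\bar v-7\sigma,\bar v-5\sigma]$, so it ends at a height in
$[\bar u-5L\sigma,\bar u-3L\sigma]$, which is below $u$. By Lemma~\ref{lem:cross}, this
height satisfies \eqref{eq:gentle}.
\end{proof}

\subsection{Rewards in the future}
Let $R$ be the least scale that is at least $\log^{10}K$.

\begin{lemma}\label{lem:reward}
For each $\Lambda$ there are $p>0$ and a power $k$ of $4$ such that the following holds for
large $K$ and $n$. Let $(u,v)$ be an $\F_x$-measurable accessible state. Let
$\ell\ge nK^{-1/3}$ be sharp, and suppose that $L=k^{3/2}\ell\le\min(x,t-x)$. Then there is
an event $E_L$ with these properties.
\begin{enumerate}[(i)]
\item It is determined by $\F_x$ and the columns from $x+L/R$ onward.
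\item Its conditional probability, given $\F_x$ and the columns from $x+L$ onward, is at
  least $p$.
\item W.o.p., the following four statements do not all hold: $E_L$ occurs, $L$ is
  $\Lambda$-gentle for $(u,v)$, $|u^*-u|\le3w$, and $A(u^*)\le v$.
\end{enumerate}
\end{lemma}
\begin{proof}
Shift coordinates so that time $x$ and height $u$ both become $0$. By
Proposition~\ref{prop:sharp}, choose $t_\ell\le\ell$ with
$\P(X_{t_\ell}\ge c_1\D_\ell)\ge c_1$. Put
\[
  \tau=L/R,\quad T=kt_\ell,\quad H=H_\tau,\quad
  h=k^{0.9}\D_\ell,\quad g=c_1k\D_\ell,\quad U_1=k^{1.2}\D_\ell.
\]
We take $k$ large and then $K$ large, and we write $\ll$ when a ratio can be made
arbitrarily small in this way. By \eqref{eq:lower} and \eqref{eq:upper},
\begin{equation}\label{eq:sizes}
  H\ll\D_L\ll h\ll g\ll U_1,\qquad \tau+T\le2k\ell\ll L,\qquad
  k\ell U_1\ll Lh,\qquad 3w\le\tau H.
\end{equation}

\emph{Predicting the slope.} Let $\cB$ be the set of states $(u',v')$ at time $L$, with
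$|u'|\le2nV$ and $v'\ge-V$, from which some path ends with nonnegative slope at the final
time. If $\gamma$ lies in the core, then $\cB$ contains a state with slope at most $V$. If
$\cB$ has no such state, or if $L$ is not gentle, we declare that $E_L$ occurs. Otherwise
let
\[
  \hat v=\min\bigl\{v'+40d/L:\ (u',v')\in\cB,\ d:=Lv'-u'\ge0\bigr\}.
\]
From now on, $u'$, $v'$, and $d$ refer to the minimizer. Let $\sigma$ be the least number of
the form $2^i\D_L$ that is at least $h+d/L$. Then $\Lambda\D_L\le\sigma\le2(h+d/L)$, and
$|\hat v|,|v'|,\sigma\le KV$. Put $v_0=v'+10\sigma-g$. All these quantities, and the height
$u(\sigma)$ from \eqref{eq:gentle}, are determined by $\F_x$ and the columns from $L$
onward. We condition on this information.

Let $E_L$ be the event that both of the following hold.
\begin{enumerate}[(a)]
\item For every $U\ge h$, each path on a subinterval of $[\tau,L]$ that stays in the cone
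  $|v_y-\hat v|\le U$, $|u_y-y\hat v|\le2yU$ gains at most $h/2+U/400$.
\item Some path in the window goes from the state
  $z_0=(u(\sigma)+\tau v_0+7\tau H,\ v_0)$ at time $\tau$ to $\cB$ at time $L$.
\end{enumerate}
This event satisfies (i).

\emph{Proof of (ii).} We first consider three events for the interval $[\tau,\tau+T]$.

Let $G_1$ be the event that for all $h\le U\le U_1$, paths in the cone gain at most
$h/4+U/800$ within this interval. Since $\D_L\ll h$, Corollary~\ref{cor:linear} at scale
$L$ gives $\P(G_1)\ge3/4$. By \eqref{eq:sizes}, $G_1$ depends only on the medium within
distance $L\sigma/2$ of the line $y\hat v$.

Let $G_2$ be the same event for $U>U_1$. Apply Corollary~\ref{cor:linear} with $k$ blocks
of length $\ell$ and $\eta=1/1600$. Then $G_2$ holds whenever $\Gamma\le k^{1.1}\D_\ell$,
so it fails with probability at most $e^{-ck^{1.1}}$.

Let $G_3$ be the event that some $U_1$-band of $T$ steps from $z_0$ gains at least $g$.
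Concatenating $k$ optimal paths of length $t_\ell$ and using \eqref{eq:confine}, we get
$\P(G_3)\ge c_1^k-e^{-ck^{1.1}}$. Both $|v_0-\hat v|$ and $|v_0-v'|$ are at most
$50\sigma+g$. So by \eqref{eq:sizes}, along any such band, both $u_y-y\hat v$ and $u_y-yv'$
stay within $L\sigma/10$ of $u(\sigma)$. In particular, $G_3$ depends only on the medium at
least $1.9L\sigma$ below the line $y\hat v$. By (A2), it is independent of $G_1$. For large
$k$, it follows that
\[
  \P(G_1\cap G_2\cap G_3)\ge c_1^k/2.
\]

Now condition also on the columns used on $[\tau,\tau+T]$, and assume that these three
events occur. By Corollary~\ref{cor:linear} and Lemma~\ref{lem:basic}(iii), the following
all hold on $[\tau+T,L]$ with probability at least $1/2$.
\begin{itemize}
\item Paths in the cone gain at most $h/4+U/800$, for every $U\ge h$.
\item There is an $(h/2)$-band $P$ from the final height of the band in $G_3$, with initial
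  slope $v_0+g=v'+10\sigma$.
\item There is an $(h/2)$-band $Q$ into $(u',v')$.
\end{itemize}
The first item completes the proof of (a). For (b), measure heights from the line $yv'$.
The path $P$ starts in $[-6.1L\sigma,-1.9L\sigma]$. Since $0\le d\le L\sigma$, the path $Q$
starts at height at least $-1.5L\sigma$ and ends at $-d\le0$. The path $P$ rises by at
least $9.5\sigma\cdot0.9L$, so it ends above $Q$. Lemma~\ref{lem:cross} now gives (b). Thus
(ii) holds with $p=c_1^k/4$.

\emph{Proof of (iii).} Assume all four statements. Assume also that (W1) holds, that
$\gamma$ lies in the core, and that there is an $H$-band of $4\tau$ steps from
$(u(\sigma),v_0+5H)$ at time $0$. These three events hold w.o.p. At time $\tau$, the band
is strictly below the path in (b), by at most $3\tau H$. For the next $\tau$ steps, its
slope exceeds the slope of that path by at least $3H$. So Lemma~\ref{lem:cross} gives
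\begin{equation}\label{eq:Blow}
  B(u(\sigma))\ge-v_0-5H.
\end{equation}

We claim that
\begin{equation}\label{eq:Bup}
  B(u^*)<-\hat v+400h.
\end{equation}
Suppose not. Along the second piece of $\gamma$, put $\lambda_y=\hat v-v_y$ and
$W_y=\max_{0\le y'\le y}|\lambda_{y'}|$. Then $W_y\ge\lambda_0\ge400h$. Since
$|u^*|\le\tau H$, this piece stays in the cone with $U=W_y$ during $[\tau,y]$. By (W1) and
(a),
\[
  \lambda_{y'}-\lambda_y\le H+h/2+W_y/400\le W_y/200\qquad(0\le y'\le y\le L).
\]
Taking $y'=0$ shows that $\lambda_y>-W_y$ for every $y$. So the maximum that defines $W_y$
is attained at a positive value of $\lambda$, and hence $\lambda_y\ge0.995W_y$. Write
$W=W_L$. The state $(u'',v'')\in\cB$ of $\gamma$ at time $L$ then satisfies
\[
  v''\le\hat v-0.995W,\qquad \hat v-W-h\le u''/L\le\hat v-397h.
\]
If $d''=Lv''-u''\ge0$, then $d''/L\le W/100$, and so $v''+40d''/L<\hat v$. If $d''<0$, then
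$(u'',u''/L)$ lies in $\cB$ and gives the value $u''/L<\hat v$. Both cases contradict the
definition of $\hat v$, which proves \eqref{eq:Bup}.

By \eqref{eq:Blow} and \eqref{eq:Bup},
\[
  B(u(\sigma))-B(u^*)\ge40d/L-10\sigma+g-400h-5H>8\sigma,
\]
since $18\sigma\le36(h+d/L)$ and $h\ll g$. But $A(u(\sigma))\ge v-8\sigma\ge A(u^*)-8\sigma$.
This contradicts the maximality of $u^*$.
\end{proof}

\subsection{Completing the induction}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We show that for a suitable fixed $K$, every large sharp $n$ satisfies
\begin{equation}\label{eq:dichotomy}
  \D_n\le(K^{1/3})^{0.49}\,\D_{n/K^{1/3}}\qquad\text{or}\qquad
  \D_n\le\tfrac12\sqrt K\,\D_{n/K}.
\end{equation}
Suppose that the first inequality fails. The ratio $\D_\ell/\D_{\ell/2}$ is bounded, and it
equals $2^{2/5}$ unless $\ell$ is sharp. So a positive fraction of the scales between
$nK^{-1/3}$ and $n$ are sharp. Hence there are $\epsilon,\beta>0$, independent of $K$, such
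that $[nK^{-1/3},nK^{-2\beta}]$ contains at least $2\epsilon\log K$ sharp scales. Take
$\Lambda$ from Lemma~\ref{lem:gentle}, then $k$ and $p$ from Lemma~\ref{lem:reward}, and
then $K$ large.

Let $x$ be a block endpoint at distance at least $nK^{-\beta}$ from both $0$ and $t$. For
each $J_i$ that contains an accessible height, let $(u,v)$ be an accessible state of largest
slope with $u\in J_i$. If $\gamma$ lies in the core and $u^*\in J_i$, then this state
exists, $|u^*-u|\le3w$, and $A(u^*)\le v$.

On the event of Lemma~\ref{lem:gentle}, at least $\epsilon\log K$ of our sharp scales $\ell$
have $k^{3/2}\ell$ gentle for $(u,v)$. From these gentle scales we select, in an
$\F_x$-measurable way, at least $c\log K/\log\log K$ scales $L_1>L_2>\cdots$ with
$L_{j+1}\le L_j/R$. Expose the columns from right to left. By parts (i) and (ii) of
Lemma~\ref{lem:reward}, the conditional probability given $\F_x$ that no $E_{L_j}$ occurs is
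at most $(1-p)^{c\log K/\log\log K}$. By part (iii),
\[
  q_x\le(1-p)^{c\log K/\log\log K}+1/K+Ce^{-c\log^2K}\le e^{-\sqrt{\log K}}.
\]
At most $CK^{1-\beta}$ block endpoints remain. Propositions~\ref{prop:sharp}
and~\ref{prop:var} now give
\[
  c_1^3\D_n^2\le\max_{t\le n}\Var X_t
  \le CK\log^4K\,\bigl(K^{-\beta}+e^{-\sqrt{\log K}}\bigr)\D_m^2.
\]
For large $K$, this implies the second inequality in \eqref{eq:dichotomy}.

The descent argument yields $\D_n\le Cn^\chi$ with $\chi=\max(0.49,\ 1/2-1/\log_2K)$. The
theorem follows from Lemma~\ref{lem:basic}(iii), after rounding $n$ up to a scale.
\end{proof}

\section{Proofs of Theorems~\ref{thm:rough}--\ref{thm:oslo}}

We take $\delta=(1/2-\chi)/3$. In each proof, part~(a) of Theorem~\ref{thm:main} and a union
bound over boundary values rule out blocked configurations, while part~(b) constructs them.
For real heights, the construction uses the following lemma.

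\begin{lemma}\label{lem:bowl}
Let $\HH=\R$, $n\ge8$, and $d>0$. Let $\bar u$ be an affine function with slope $\bar v$.
With probability at least $1-Ce^{-cd/n^\chi}$, there is $u\ge\bar u-4nd$ on $[0,n]$ that
equals $\bar u$ at both endpoints and satisfies
\[
  u_1-u_0\le\bar v-d,\qquad u_n-u_{n-1}\ge\bar v+d,\qquad
  \nabla^2u_x+F_c-8d/n\le f_x(u_x)\quad(0<x<n).
\]
\end{lemma}
\begin{proof}
By tilting, we may assume that $\bar u=0$. Theorem~\ref{thm:main}(b) gives an
$(F_c-8d/n)$-path from $(0,-3d)$ with $|v_y+3d-8dy/n|\le d$. It satisfies $v_1\le-d$,
$u\ge-4nd$, and $u_n\ge0$. Construct a second path in the same way from right to left, and
take the pointwise minimum of the two. Minima preserve the last inequality in the
statement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rough}]
By (A1), we may assume that $a=F_c/\mu^2$. Then \eqref{eq:massive} reads
$\nabla^2u_x+F_c-\mu^2u_x\le f_x(u_x)$. Let $n=\lceil1/\mu\rceil$. It suffices to show that
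\begin{equation}\label{eq:tail}
  \P(|u_0^\mu|>U)\le Cn^3e^{-cU/n^{1+\chi}}\qquad\text{for }U\ge20n^{1+\chi},
\end{equation}
since this gives $\E(u_0^\mu)^2\le Cn^{2+2\chi}\log^2n$.

For the upper tail, place nodes at the times $in$, $i\in\Z$, with heights
$U_i=U(1+|i|/100)$. Connect consecutive nodes by Lemma~\ref{lem:bowl} with $d=U'/(16n)$,
where $U'$ is the smaller of their two heights. Between the nodes we have $u\ge3U'/4$, so
$\mu^2u\ge8d/n$ and \eqref{eq:massive} holds. At the $i$th node,
$\nabla^2u\le-U_i/(20n)$. So \eqref{eq:massive} holds there too, unless
$f_{in}(U_i)<F_c-U_i/(20n)$. The failure probabilities sum to at most
$Ce^{-cU/n^{1+\chi}}$, and otherwise $u_0^\mu\le U$.

For the lower tail, suppose that some $u$ in the definition of $u^\mu$ has $u_0\le-U$. Let
$x$ minimize $u_x+|x|$. Then $u_x-u_{x-1}\le1$ and $u_{x+n}\ge u_x-n$. Also,
$u_x\in[-j-1,-j]$ for an integer $j\ge U+|x|-1$. As long as $u\le-j/2$, the configuration
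$u$ is an $(F_c+\mu^2j/2)$-path. By Theorem~\ref{thm:main}(a), outside an event of
probability $Ce^{-cj/n^{1+\chi}}$, every such path from $[-j-1,-j]\times\{1\}$ at time $x$
has slope at most $1+j/(8n)-\mu^2jy/2$ after $y\le n$ steps. In that case $u$ does stay
below $-j/2$ for $n$ steps, and
\[
  u_{x+n}-u_x\le n+j/8-j/4<-n,
\]
which is a contradiction. Summing over $x$ and $j$ proves \eqref{eq:tail}.
\end{proof}

In the remaining two proofs, we may assume that $N$ is large. Put $d=N^{\chi+3\delta/2}$,
which equals $N^{1/2-3\delta/2}$.

\begin{proof}[Proof of Theorem~\ref{thm:force}]
Apply Lemma~\ref{lem:bowl} with $n=N$ and $\bar u=0$, and identify the two endpoints. The
resulting configuration is blocked at force $F_c-8d/N$ if $f_0(0)\ge F_c-2d$. Hence
$F_c(N,M)\ge F_c-8d/N$ with the required probability.

Next apply Theorem~\ref{thm:main}(a) to each starting site on the ring, each integer
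$j\le M$, and each $\epsilon\in\{-8d/N,\,30d/N\}$. With the required probability, all
$(F_c+\epsilon)$-paths from $[j,j+1]\times\{0\}$ have slope at most
$d+j^-/(2N)-\epsilon y$ after $y\le N$ steps.

Let $u$ be blocked at a force $F\ge F_c-8d/N$, with $u_0\in[0,M]$. Traverse the ring from a
minimum of $u$, where the incoming slope is nonpositive. Here $j=\lfloor\min u\rfloor$
satisfies $j^-\le\osc u+1$. The first value of $\epsilon$ gives $\osc u\le9Nd+j^-/2$, and so
$\osc u\le19Nd$. If $F\ge F_c+30d/N$, then the second value shows that the total change in
height around the ring is at most $Nd+10Nd-15Nd<0$. This is impossible. Hence
$F_c(N,M)\le F_c+30d/N$. The bound on $\osc u$ also shows, by compactness, that the supremum
is attained.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:oslo}]
Let $u_x$ be the number of topplings at $x$, let $u_0=t$, and let $f_x(u)$ be the threshold
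at $x$ after $u$ topplings. Then $h_x=u_{x-1}-u_x$. Stability says that $(u_x,-h_x)$ is a
$0$-path on $[1,N+1]$ with final slope $0$, where $u_{N+1}=u_N$. Since $0\le h_x\le2N$, the
pair $(u_{x-1},h_x)$ takes $O(N^3)$ possible values.

Fix $x$ and put $n=N+1-x$. The gain on $[x,N+1]$ is $h_x$. Theorem~\ref{thm:main}(a),
tilting, and a union bound over the possible values give $h_x\le F_cn+2d$ with the required
probability.

For the lower bound, put $h'=\lfloor F_cn-2d\rfloor$, which we may assume is positive. By
Theorem~\ref{thm:main}(b) and a union bound over $u_{x-1}$, there is a $0$-path $u'$ from
$(u_{x-1}-h',-h')$ at time $x$ with nonnegative slope at time $N+1$ and all slopes at least
$-3N$. Its heights are nonnegative because $t\ge10N^2$. Put $u'_{x-1}=u_{x-1}$. We claim that
$u\le u'$ on $[x,N]$. Otherwise, consider the first toppling that takes the count at some
$y\in[x,N]$ above $u'_y$. Just before it, the count at $y$ is $u_y'$, and the counts at the
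neighbors of $y$ are at most their values in $u'$. So $y$ is stable and cannot topple. This
proves the claim, and therefore $h_x\ge h'$.

A union bound over $x$ gives $|h_x-F_c(N+1-x)|\le3d$ for all $x$. Finally,
$u_x=t-\sum_{y\le x}h_y$. Applying the height bound after $t$ and after $t+1$ grains shows
that the next avalanche has at most $N(1+6Nd)\le N^{5/2-\delta}$ topplings.
\end{proof}

\section*{Artificial intelligence disclosure}
This paper was written by an AI system and has not been checked by a human referee.

\end{document}
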